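\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\VSP}{VSP}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Universality of Waring decompositions of ternary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
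We encode arbitrary systems of polynomial equations in ternary forms that are apolar to a union of lines. As a result, every variety is birational to the variety of minimal sums of powers of a plane curve, and computing the Waring rank is NP-hard already in three variables.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The purpose of this note is to show that the minimal Waring decompositions of a form in three variables can have arbitrary local and birational geometry.

The \emph{Waring rank} $\rk(F)$ of a complex form $F$ of degree $d$ is the least $r$ such that $F=\ell_1^d+\cdots+\ell_r^d$ for linear forms $\ell_i$. The expressions of this length are parameterized by a subscheme $W(F)$ of the Hilbert scheme of $r$ points, whose closure is the \emph{variety of sums of powers} $\VSP(F,r)$. For binary forms, Sylvester's theorem \cite{Sylvester} gives a complete picture: $W(F)$ is open in a projective space, and the rank can be computed in polynomial time (see \cite{ComasSeiguer}). Ternary forms are richer. For a general ternary form of degree $4$, $5$, $6$, $7$ or $8$, the variety of sums of powers is respectively a Fano threefold of genus $12$, a point, a K3 surface of genus $20$, five points, or sixteen points \cite{Mukai, RanestadSchreyer}. Much less is known about special forms. There are criteria for uniqueness \cite{AngeliniChiantini}, descriptions of real decompositions in low degree \cite{MMSV}, and extensions of Sylvester's algorithm \cite{BCMT}. These leave two basic questions. Which schemes arise as $W(F)$? Can the rank be computed efficiently when the number of variables is fixed?

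If the number of variables is allowed to grow, rank problems are known to be hard. H\aa stad \cite{Hastad} proved that tensor rank is NP-hard. Shitov \cite{Shitov} and Schaefer and \v{S}tefankovi\v{c} \cite{SchaeferStefankovic} showed that it is as hard as solving arbitrary polynomial systems, and Shitov proved the same for the Waring rank of cubic forms, confirming a conjecture of Hillar and Lim \cite{HillarLim}. These reductions need more variables as the system grows. To our knowledge, no hardness or universality theorem was known for any fixed number of variables. We prove both in three variables, the smallest number that Sylvester's theorem allows.

Let $k$ be a field of characteristic zero. The rank of a form over $k$ is always taken over the algebraic closure, and $W(F)$ is then a scheme over $k$ (see \S\ref{sec:preliminaries}). A decomposition of a real form is \emph{real} if it can be written as $\sum\pm\ell_i^d$ with real $\ell_i$. The \emph{real rank} is the least length of a real decomposition.

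\begin{theorem*}[\protect{\ref{thm:main}}]
Let $Y$ be a nonempty quasi-projective scheme over $k$.
\begin{enumerate}
\item Let $\Sigma\subset Y$ be a finite set of closed points. For every sufficiently large even $d$, there is a ternary form $F$ of degree $d$ over $k$ such that $W(F)$ is isomorphic to a dense open subscheme of $Y$ containing $\Sigma$.
\item Suppose $k=\RR$, $Y$ is affine and $Y(\RR)$ is nonempty and compact. For every sufficiently large even $d$, there is a real ternary form of degree $d$ whose real and complex ranks agree and whose space of minimal real decompositions is homeomorphic to $Y(\RR)$.
\end{enumerate}
\end{theorem*}

This is a universality theorem in the spirit of Mn\"ev \cite{Mnev} and Vakil \cite{Vakil}, in which no auxiliary smooth factor is needed. We draw several consequences in \S\ref{sec:examples}. Examples \ref{ex:finite} and \ref{ex:birational} give the following.

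\begin{corollary}
Every complex variety is birational to $\VSP(F,\rk F)$ for some ternary form $F$. Every singularity occurs on some $W(F)$, and every nonempty finite scheme is isomorphic to some $W(F)$.
\end{corollary}

The construction is effective. We encode a form by the list of all its coefficients, so a ternary form of degree $d$ is a list of $\binom{d+2}{2}$ numbers. Let $\exists\RR$ denote the class of problems that reduce in polynomial time to the existential theory of the reals. Examples \ref{ex:partition} and \ref{ex:etr} answer the second question.

\begin{corollary}\label{cor:hard}
Given a ternary form $F$ with rational coefficients and an integer $r$, it is NP-hard to decide whether $\rk(F)\le r$. It is $\exists\RR$-complete to decide whether the real rank of $F$ is at most $r$.
\end{corollary}

Our forms are sums of binary forms attached to a set of concurrent lines and one transversal. Splitting a ternary form along lines is the method by which De Paris \cite{DeParis} bounds the maximal rank from above. Here we need a matching lower bound, and a Cayley--Bacharach argument of the kind used to prove identifiability \cite{AngeliniChiantini} forces every minimal decomposition onto the lines. Sylvester's theorem then describes the choices on each line. The common point of the concurrent lines imposes linear equations on these choices, while the transversal imposes equations of the form $uv=1$. Together these suffice to encode any system.

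\subsection*{Organization of the paper} Section \ref{sec:preliminaries} collects what we need about sums of powers, binary forms and systems of equations. Section \ref{sec:construction} builds the forms and proves Theorem \ref{thm:main}. Section \ref{sec:examples} applies the construction to particular schemes.

\section{Preliminaries}\label{sec:preliminaries}
This section fixes notation and records three elementary facts. General references are \cite{IarrobinoKanev, RanestadSchreyer} for sums of powers and \cite{EGH} for the Cayley--Bacharach property. Let $K$ be an algebraic closure of $k$ and let $S=k[x,y,z]$.

\subsection*{Varieties of sums of powers} Through the apolarity pairing, we regard a ternary form of degree $d$ as a linear functional $F\colon S_d\to k$. The $d$th powers of linear forms become the evaluations at vectors of $K^3$. A \emph{decomposition} of length $r$ is therefore an identity
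\begin{equation}\label{eq:decomposition}
F(h)=\sum_{p\in\Gamma}w_p\,h(p)\qquad(h\in S_d),
\end{equation}
where $\Gamma\subset\PP^2(K)$ consists of $r$ points with chosen coordinates and the weights $w_p\in K$ are nonzero.

Let $U$ be the open subscheme of the Hilbert scheme of $r$ points in $\PP^2$ parameterizing reduced schemes that impose independent conditions on $S_d$. The degree $d$ parts of their ideals form a subbundle of $S_d\otimes\OO_U$. We let $W_r(F)\subset U$ be the zero scheme of the restriction of $F$ to this subbundle, and we set $W(F)=W_{\rk(F)}(F)$. The points of a minimal decomposition impose independent conditions, since otherwise one of them could be removed. Hence the $K$-points of $W(F)$ are exactly the minimal decompositions.

A \emph{test algebra} is a local Artinian $K$-algebra $R$ with residue field $K$. An $R$-point of $W_r(F)$ is a set $\Gamma$ of $r$ points of $\PP^2(R)$, whose reduction lies in $U$, such that (\ref{eq:decomposition}) holds for some $w_p\in R$. A morphism of finite type $k$-schemes that is bijective on $R$-points for all test algebras is \'etale and bijective over $K$, so it is an isomorphism.

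\subsection*{Binary forms} We view a polynomial in $t$ of degree at most $j$ as a binary form of degree $j$, which vanishes at $\infty$ if its degree in $t$ is less than $j$. We extend residues $R$-linearly to $\Omega_{K(t)/K}\otimes_KR$, so the residue theorem holds over every test algebra. The symbol $\Res_{g=0}$ denotes the sum of the residues at the finite zeros of the reduction of $g$. If $g\in R[t]$ has squarefree reduction and $\phi$ is regular at its zeros, then $\Res_{g=0}\phi\,dt/g$ is the sum of $\phi(p)/g'(p)$ over the roots $p\in R$ of $g$. We use Sylvester's theorem in the following form.

\begin{lemma}\label{lem:sylvester}
Let $f,g$ be coprime binary forms over $k$ of positive degrees with sum $D+2$, and suppose $g$ does not vanish at $\infty$. For a binary form $h$ of degree $D$, set
\[
\rho(h)=\Res_{g=0}\frac{h\,dt}{fg}.
\]
Let $B$ be a binary form of degree $j\le D$ over a test algebra. Then $\rho(Bh)=0$ for all $h$ of degree $D-j$ if and only if $B\in(f,g)$.
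\end{lemma}

\begin{proof}
The functional $\rho$ kills multiples of $g$. It kills multiples of $f$ by the residue theorem, since $h\,dt/g$ is regular at $\infty$ when $\deg h\le\deg g-2$. It is nonzero, because the forms of degree $D$ surject onto $k[t]/(g)$. The quotient of the ring of binary forms by $(f,g)$ is Gorenstein with socle in degree $D$, so $\rho$ induces a perfect pairing between its pieces of degrees $j$ and $D-j$. The pairing stays perfect after extension of scalars.
\end{proof}

\subsection*{The Cayley--Bacharach property} A linear relation among point evaluations has the following standard consequences.

\begin{lemma}\label{lem:CB}
Let $\Gamma\subset\PP^2(K)$ be finite and nonempty. Suppose that $\sum_{p\in\Gamma}w_ph(p)=0$ for all $h\in S_e$, where all $w_p\neq0$. Then $|\Gamma|\ge e+2$. If $2b\le e$, then $\Gamma$ imposes at most $|\Gamma|/2$ conditions on forms of degree $b$.
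\end{lemma}

\begin{proof}
Products of linear forms show that any set of at most $e+1$ points imposes independent conditions in degree $e$. For the second claim, choose a linear form $\ell$ that vanishes nowhere on $\Gamma$. The image of $S_b\otimes K$ in $K^\Gamma$ is isotropic for the nondegenerate diagonal bilinear form with entries $w_p\ell(p)^{e-2b}$.
\end{proof}

\subsection*{Reciprocal systems} A \emph{reciprocal system} in $m\ge1$ variables is a closed subscheme of $\Spec k[z_1^{\pm1},\dots,z_m^{\pm1}]$ given by equations that are affine-linear in $z_1,\dots,z_m,z_1^{-1},\dots,z_m^{-1}$. It is classical that multiplication can be expressed through addition and inversion. The same device underlies the hardness proof in \cite{AAM}.

\begin{proposition}\label{prop:reciprocal}
Let $Y$ be an affine scheme of finite type over $k$. Let $\Sigma$ be either a finite set of closed points of $Y$ or, if $k\subset\RR$, a compact subset of $Y(\RR)$. Then some open neighborhood of $\Sigma$ in $Y$ is isomorphic to a reciprocal system.
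\end{proposition}

\begin{proof}
By introducing new variables and using $2uv=(u+v)^2-u^2-v^2$, we may assume that $Y\subset\Aff^j$, with $j\ge1$, is defined by equations that are affine-linear in the coordinates $y_i$ and their squares. Choose an integer $c$ such that no $y_i+c$ or $y_i+c+1$ vanishes at a point of $\Sigma$. In the torus with coordinates $z_i,z_i',z_i''$, the equations
\[
z_i'=z_i+1,\qquad \frac1{z_i''}=\frac1{z_i}-\frac1{z_i'}
\]
say that $z_i'=z_i+1$ and $z_i''=z_i^2+z_i$. Setting $y_i=z_i-c$ identifies their zero scheme with the open subset of $\Aff^j$ where all $y_i+c$ and $y_i+c+1$ are invertible. On this subset $y_i$ and $y_i^2=z_i''-(2c+1)z_i+c^2$ are affine-linear in the new coordinates.
\end{proof}

\section{The construction}\label{sec:construction}
We now attach a ternary form to a reciprocal system and determine its minimal decompositions. The first step is to put the system in a convenient shape.

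\subsection*{The equations} Let $n=2q\ge4$. Fix distinct positive integers $a_1,\dots,a_n$, a nonempty set $I\subset\{2,4,\dots,n\}$, and an even integer $e_0$ with $0\le e_0\le n-2$. For a polynomial $P$, put
\[
v_i(P)=\begin{cases}P(a_i)&\text{if }i\notin I,\\-1/P(a_i)&\text{if }i\in I,\end{cases}
\qquad\text{and let}\qquad
\alpha_s=\prod_{i=1}^{2s-2}\frac{a_{2s}-a_i}{a_{2s-1}-a_i}.
\]
Given constants $\beta_{sj},\gamma_s\in k$, let $Z$ be the scheme of polynomials $P$ of degree at most $e_0$ such that $P(a_i)$ is invertible for $i\in I$ and
\begin{equation}\label{eq:system}\tag{$\ast$}
v_{2s}(P)=\alpha_sP(a_{2s-1})+\sum_{j<s}\beta_{sj}P(a_{2j-1})+\gamma_s\qquad(1\le s\le q).
\end{equation}

\begin{proposition}\label{prop:shape}
A reciprocal system with $m$ variables and $l$ equations is isomorphic to such a scheme $Z$, with $n=6m+2l+4$.
\end{proposition}

\begin{proof}
Take $e_0=4m$. For $s\le2m+1$, set $a_{2s-1}=2s-1$, $a_{2s}=2s$, $2s\notin I$ and $\beta_{sj}=\gamma_s=0$. These $2m+1$ equations are linear and define a vector space $V$ of dimension at least $2m$. If $P\in V$ vanishes at $a_1,a_3,\dots,a_{4m+1}$, then it has $4m+2$ zeros, so $P=0$. Thus the evaluations at these $2m+1$ points span $V^*$. In particular $\dim V\le2m+1$, and for $s>2m+1$ the right side of (\ref{eq:system}) can be made any affine-linear function on $V$.

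The evaluations at the $4m+1$ integers $4m+3,\dots,8m+3$ also span $V^*$. Choose $m$ of these integers $b_j$ so that the functions $z_j=P(b_j)$ are linearly independent on $V$. Complete them to a basis of $V^*$ by functions $\bar z_1,\dots,\bar z_m$ and possibly one more function $z_0$. If $\dim V=2m$, put $z_0=0$.

For $s=2m+1+j$ with $1\le j\le m$, take $a_{2s}=b_j$ and $2s\in I$, and make the right side of (\ref{eq:system}) equal to $-\bar z_j$. This imposes $z_j\bar z_j=1$. For the last $l+1$ values of $s$, take $2s\notin I$. Then (\ref{eq:system}) is an arbitrary affine-linear equation on $V$, and we impose $z_0=0$ together with the $l$ given equations, with $\bar z_j$ in place of $z_j^{-1}$. The $a_i$ not specified above are taken to be the smallest unused positive integers.
\end{proof}

\subsection*{The lines} Fix an even integer $d\ge3n^2$. Let $L_0$ be the line $z=0$, and for $1\le i\le n$ let $L_i$ be the line $y=a_ix$. Their union $C$ has equation $c=z\prod(y-a_ix)$. Its singular points are $o=(0:0:1)$ and the points $p_i=(1:a_i:0)$. For $0\le i\le n$, let $c_i\in S_n$ be obtained from $c$ by omitting the factor that defines $L_i$. We write the restrictions of a form $h$ to the lines as
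\[
h_0(t)=h(1,t,0),\qquad h_i(t)=h(t,a_it,1)\quad(1\le i\le n).
\]
For $h\in S_d$ and $i\ge1$, the coefficient of $t^d$ in $h_i$ is $h_0(a_i)$. Put $A(t)=\prod_{i=1}^n(t-a_i)$. The restriction $\Pi_i$ of $c_i$ to $L_i$ is
\[
\Pi_0=A,\qquad \Pi_i=A'(a_i)\,t^{n-1}\quad(1\le i\le n).
\]

Call a tuple $(T_1,\dots,T_n)$ of power series in $t$ \emph{planar} if for each $\sigma\le n-2$ there is a polynomial $r_\sigma$ of degree at most $\sigma$ such that the coefficient of $t^\sigma$ in $T_i$ is $r_\sigma(a_i)$ for all $i$. This depends only on the $T_i$ modulo $t^{n-1}$, and it is unaffected if all the $T_i$ are multiplied by the same unit. A tuple is planar if and only if
\begin{equation}\label{eq:planar}
\sum_{i=1}^n\Res_{t=0}\frac{h_iT_i\,dt}{\Pi_i}=0\qquad\text{for all }h\in S_d.
\end{equation}
Indeed, if $T_{i,\sigma}$ is the coefficient of $t^\sigma$ in $T_i$, then testing (\ref{eq:planar}) on monomials gives the conditions $\sum_ia_i^jT_{i,\sigma}/A'(a_i)=0$ for $0\le j\le n-2-\sigma$. For fixed $\sigma$ they define a space of dimension $\sigma+1$. This space contains the values of all polynomials of degree at most $\sigma$, because $\sum_ia_i^j/A'(a_i)=0$ for $j\le n-2$.

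The next proposition shows that the point $o$ can impose the linear part of (\ref{eq:system}). Set $e_{2s-1}=e_{2s}=2s-2$ for $1\le s\le q$.

\begin{proposition}\label{prop:linear}
There are $\epsilon_1,\dots,\epsilon_n\in1+tk[t]$ with the following property. Let $\mathcal V$ be the vector space of tuples $(P_1,\dots,P_n)$ of polynomials such that $\deg P_i\le e_i$ and $(P_i/\epsilon_i)$ is planar. Let $u_i$ be the coefficient of $t^{e_i}$ in $P_i$. Then $(P_i)\mapsto(u_i)$ is an isomorphism from $\mathcal V$ onto the subspace of $k^n$ defined by
\[
u_{2s}=\alpha_su_{2s-1}+\sum_{j<s}\beta_{sj}u_{2j-1}\qquad(1\le s\le q).
\]
\end{proposition}

\begin{proof}
We take $\epsilon_i=\sum_l\theta_{i,l}t^{2l}$ with $\theta_{i,0}=1$, where $\epsilon_i=1$ for odd $i$ and $\theta_{2s,l}=0$ for $l\ge s$. An element of $\mathcal V$ is the same as a sequence of polynomials $r_0,\dots,r_{n-2}$ with $\deg r_\sigma\le\sigma$ such that
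\[
\sum_l\theta_{i,l}\,r_{\sigma-2l}(a_i)=0\qquad\text{whenever }e_i<\sigma\le n-2.
\]
For $\sigma=e_i$ the same sum equals $u_i$. If $\sigma$ is odd, the conditions concern $i\le\sigma+1$, and by induction they say that $r_\sigma=0$. If $\sigma=2s-2$, they concern $i\le\sigma$. Together with the value $r_\sigma(a_{2s-1})=u_{2s-1}$, which is unconstrained, they determine $r_\sigma$ from the earlier polynomials. Hence $u_1,u_3,\dots,u_{n-1}$ are coordinates on $\mathcal V$, for any choice of the $\theta_{i,l}$.

Write $r_{2s-2}=\sum_{j\le s}\rho_{s,j}\,u_{2j-1}$, where $\rho_{s,j}$ is a polynomial of degree at most $2s-2$. Then
\[
\rho_{s,s}(t)=\prod_{i=1}^{2s-2}\frac{t-a_i}{a_{2s-1}-a_i}.
\]
For $j<s$, the polynomial $\rho_{s,j}$ is determined by $\rho_{s,j}(a_{2s-1})=0$ and
\begin{equation}\label{eq:rho}
\rho_{s,j}(a_i)=-\sum_{l=1}^{s-j}\theta_{i,l}\,\rho_{s-l,j}(a_i)\qquad(i\le2s-2).
\end{equation}
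In particular, $\rho_{s,j}$ depends only on $\epsilon_1,\dots,\epsilon_{2s-2}$. The coefficient of $u_{2s-1}$ in $u_{2s}$ is $\rho_{s,s}(a_{2s})=\alpha_s$. For $j<s$, the coefficient of $u_{2j-1}$ in $u_{2s}$ has the required value if
\begin{equation}\label{eq:theta}
\sum_{l=0}^{s-j}\theta_{2s,l}\,\rho_{s-l,j}(a_{2s})=\beta_{sj}.
\end{equation}
Since $\rho_{j,j}(a_{2s})\ne0$, we can solve these equations successively for $\theta_{2s,1},\dots,\theta_{2s,s-1}$. Doing so for $s=1,\dots,q$ in turn proves the proposition.
\end{proof}

We fix these $\epsilon_i$. For a polynomial $P_0$ of degree at most $e_0$, with coefficients in any $k$-algebra $R$, the \emph{associated tuple} is the element $(P_1,\dots,P_n)$ of $\mathcal V\otimes R$ with $u_{2s-1}=P_0(a_{2s-1})$ for all $s$. It depends linearly on $P_0$.

\subsection*{The forms} For $0\le i\le n$, set
\[
m_i=\frac{d-n+e_i}2+1,\qquad\text{and let}\qquad r=\sum_{i=0}^nm_i.
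\]
Since $0\le e_i\le n-2$ and $d\ge3n^2\ge12n$, we have
\begin{equation}\label{eq:degrees}
5n<\frac d2-n+2\le m_i-e_i\le m_i\le\frac d2.
\end{equation}
Choose $f_i,g_i\in k[t]$, with $g_i$ of degree exactly $m_i$, subject to two conditions.
\begin{enumerate}
\item[(a)] For $i\ge1$, we have $f_i=t^{m_i-e_i-1}$ and $g_i^2\equiv G^2\epsilon_i\pmod{t^{n-1}}$, where $G\in k[t]$ is independent of $i$ and $G(0)\ne0$. Let $\lambda_i$ be the leading coefficient of $g_i$.
\item[(b)] The polynomials $f_0$ and $g_0$ are coprime, and $\deg f_0<n$. The pair $(f_0(a_i),g_0(a_i))$ equals $(0,\lambda_i)$ if $i\notin I$ and $(\lambda_i,0)$ if $i\in I$.
\end{enumerate}
Proposition \ref{prop:roots} exhibits such a choice. We regard $f_i$ as a binary form of degree $m_i-e_i$. Then $f_i$ and $g_i$ are coprime binary forms whose degrees add up to $d-n+2$. Each $f_i$ vanishes at a singular point of $C$, namely at $o$ if $i\ge1$ and at $p_1$ if $i=0$.

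Define functionals on $S_d$ by
\[
\varphi_i(h)=-\bigl(\Res_{f_i=0}+\Res_\infty\bigr)\frac{h_i\,dt}{\Pi_if_ig_i}\quad(0\le i\le n),
\qquad
\eta_i(h)=\frac{h_0(a_i)}{\lambda_i^2A'(a_i)}\quad(1\le i\le n).
\]
They are defined over $k$. Our form is
\[
F=\sum_{i=0}^n\varphi_i+\sum_{s=1}^q\gamma_s\eta_{2s}.
\]
It kills all multiples of $c$. Since $c_i$ vanishes at every $p_j$ and on every line other than $L_i$, the residue theorem gives
\begin{equation}\label{eq:restriction}
F(c_ih)=\varphi_i(c_ih)=\Res_{g_i=0}\frac{h_i\,dt}{f_ig_i}\qquad(h\in S_{d-n}).
\end{equation}

\begin{proposition}\label{prop:residues}
Let $R$ be a test algebra. Let $P_0,\dots,P_n\in R[t]$ satisfy $\deg P_i\le e_i$, and suppose $P_0(a_i)$ is a unit for $i\in I$. Set
\[
B_i=g_i+P_if_i,\qquad\psi_i(h)=\Res_{B_i=0}\frac{h_i\,dt}{\Pi_if_iB_i}\quad(h\in S_d).
\]
\begin{enumerate}
\item The reduction of $B_i$ has degree $m_i$ and is coprime to $\Pi_if_i$. In particular, its zeros are smooth points of $C$.
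\item We have $\psi_i(c_ih)=F(c_ih)$ for all $h\in S_{d-n}$.
\item We have $F=\sum_{i=0}^n\psi_i$ if and only if $P_0\in Z(R)$ and $(P_1,\dots,P_n)$ is its associated tuple.
\end{enumerate}
\end{proposition}

\begin{proof}
The polynomial $P_if_i$ has degree less than $m_i$, by (\ref{eq:degrees}) when $i=0$. Hence $B_i$ has the same leading term as $g_i$. Moreover $B_i\equiv g_i$ modulo $f_i$, and $B_0(a_i)=\lambda_iP_0(a_i)$ for $i\in I$. This proves (1).

We compare $\psi_i$ with $\varphi_i$ by means of the residue theorem and the identity
\[
\frac{h_i\,dt}{\Pi_if_ig_i}-\frac{h_i\,dt}{\Pi_if_iB_i}=\omega_i,\qquad\text{where}\qquad\omega_i=\frac{h_iP_i\,dt}{\Pi_ig_iB_i}.
\]
First let $i\ge1$. Then $\psi_i(h)-\varphi_i(h)$ is the sum of the residues of $\omega_i$ at $0$ and $\infty$. By (\ref{eq:degrees}), $B_i\equiv g_i\pmod{t^{n-1}}$. The numerator of $\omega_i$ has degree at most $d+e_i$, and the denominator has degree $d+e_i+1$. Writing $u_i$ for the coefficient of $t^{e_i}$ in $P_i$, we obtain
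\begin{equation}\label{eq:psi_i}
\psi_i(h)=\varphi_i(h)+\Res_{t=0}\frac{h_iP_i\,dt}{\Pi_ig_i^2}-u_i\eta_i(h).
\end{equation}

Now let $i=0$. The denominator of $\omega_0$ has degree $d+e_0+2$, so $\omega_0$ is regular at $\infty$. Among the zeros of $f_0$, it can have poles only at the $a_i$ with $i\notin I$, where its residue is $P_0(a_i)\eta_i(h)$. The differential defining $\psi_0$ has further poles at the $a_i$ with $i\in I$, with residues $\eta_i(h)/P_0(a_i)$. Therefore
\begin{equation}\label{eq:psi_0}
\psi_0(h)=\varphi_0(h)+\sum_{i=1}^nv_i(P_0)\eta_i(h).
\end{equation}
The terms added to $\varphi_i$ in (\ref{eq:psi_i}) and (\ref{eq:psi_0}) vanish on multiples of $c_i$. Together with (\ref{eq:restriction}), this proves (2).

Adding these formulas gives
\[
\sum_{i=0}^n\psi_i(h)-F(h)=\Bigl(\sum_{i=1}^n(v_i(P_0)-u_i)\eta_i(h)-\sum_{s=1}^q\gamma_s\eta_{2s}(h)\Bigr)+\sum_{i=1}^n\Res_{t=0}\frac{h_iP_i\,dt}{\Pi_ig_i^2}.
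\]
The term in parentheses involves only the monomials of $h$ of degree $d$ in $x,y$, and the last sum involves only those of degree at most $n-2$. So the total is zero if and only if both parts are. The $\eta_i$ are linearly independent, so the first part vanishes exactly when
\[
u_{2s-1}=P_0(a_{2s-1}),\qquad u_{2s}=v_{2s}(P_0)-\gamma_s\qquad(1\le s\le q).
\]
By (\ref{eq:planar}) and (a), the second vanishes exactly when $(P_i/\epsilon_i)$ is planar. Proposition \ref{prop:linear} now gives (3).
\end{proof}

A point $P_0$ of $Z$ and its associated tuple determine polynomials $B_0,\dots,B_n$. Let $Z^\circ\subset Z$ be the open subscheme where all their discriminants are invertible.

\begin{proposition}\label{prop:decompositions}
We have $\rk(F)\ge r$ and $W_r(F)\cong Z^\circ$. The isomorphism sends a point of $Z^\circ$ to the union of the zero sets of the $B_i$ on the lines $L_i$.
\end{proposition}

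\begin{proof}
Consider a decomposition (\ref{eq:decomposition}) of $F$ over $K$ with $|\Gamma|\le r$. We first show that $\Gamma\subset C$. Put $b=d/2-n+1$, and let $h$ be a form of degree $b$ vanishing on $\Gamma$. Then $F(c_ihh')=0$ for all $h'\in S_{d-n-b}$. By (\ref{eq:restriction}) and Lemma \ref{lem:sylvester}, the binary form $h_i$ lies in $(f_i,g_i)$. Since $b<m_i-e_i$, it is zero. This holds for all $i$, so $c$ divides $h$. Thus $\Gamma$ imposes at least
\[
\binom{b+2}2-\binom{b-n+1}2=(n+1)\Bigl(\frac d2-\frac{3n-4}2\Bigr)
\]
conditions in degree $b$. As $|\Gamma|\le(n+1)d/2$, the number of conditions falls short of $|\Gamma|$ by at most $(n+1)(3n-4)/2$.

Suppose that $\Gamma'=\Gamma\setminus C$ is nonempty. Since $F$ kills multiples of $c$,
\[
\sum_{p\in\Gamma'}w_pc(p)h(p)=0\qquad(h\in S_{d-n-1}).
\]
We have $2b\le d-n-1$. By Lemma \ref{lem:CB}, the shortfall in degree $b$ is at least $|\Gamma'|/2$ for $\Gamma'$, hence also for $\Gamma$. The same lemma gives $|\Gamma'|\ge d-n+1$. Therefore
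\[
d-n+1\le(n+1)(3n-4)=3n^2-n-4,
\]
which contradicts $d\ge3n^2$. We conclude that $\Gamma\subset C$.

Let $\Gamma_i$ be the set of points of $\Gamma\cap L_i$ that are smooth on $C$, and let $B$ be the binary form of degree $|\Gamma_i|$ that defines it. The form $c_i$ vanishes on $\Gamma\setminus\Gamma_i$. If $|\Gamma_i|\le m_i$, then (\ref{eq:restriction}) and Lemma \ref{lem:sylvester} give $B\in(f_i,g_i)$. But $f_i$ vanishes at a singular point of $C$, so it does not divide $B$. Hence $|\Gamma_i|\ge m_i$ for every $i$. It follows that $\rk(F)\ge r$, and that $\Gamma$ is the disjoint union of the $\Gamma_i$, with $|\Gamma_i|=m_i$.

Any set consisting of $m_i$ smooth points of $C$ on each $L_i$ imposes independent conditions in degrees $d-n-1$ and higher. Indeed, a point on $L_i$ is separated from the others by the product of $c_i$ with $m_i-1$ linear forms, and $n+m_i-1\le d-n-1$. So the zeros of the $B_i$ define a morphism $Z^\circ\to U$. Over a test algebra, $\psi_i$ is a linear combination of the evaluations at the zeros of $B_i$. By Proposition \ref{prop:residues}(3), the equations of $W_r(F)$ vanish at all points of $Z^\circ$ with values in test algebras, and hence on $Z^\circ$. We obtain a morphism $Z^\circ\to W_r(F)$, and it remains to show that it is bijective on $R$-points for every test algebra $R$.

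Let $\Gamma\in W_r(F)(R)$, with weights $w_p\in R$. Since $\rk(F)\ge r$, the weights are units, and the reduction of $\Gamma$ has the shape just described. We have $\sum_pw_pc(p)h(p)=0$ for all $h\in S_{d-n-1}$. By independence and Nakayama's lemma, $c(p)=0$ for all $p\in\Gamma$. Thus $\Gamma$ is the union of sets $\Gamma_i\subset L_i(R)$ of size $m_i$, on which $c_i$ takes unit values.

By Lemma \ref{lem:sylvester}, the equation of $\Gamma_i$ lies in $(f_i,g_i)$. Its reduction is not divisible by $f_i$, so after scaling it equals $B_i=g_i+P_if_i$ for a unique $P_i\in R[t]$ of degree at most $e_i$. Since the reduction of $\Gamma_0$ avoids the points $p_j$, the value $P_0(a_j)$ is a unit for $j\in I$. Proposition \ref{prop:residues}(2) gives
\[
\sum_{p\in\Gamma_i}w_pc_i(p)h(p)=F(c_ih)=\psi_i(c_ih)\qquad(h\in S_{d-n}).
\]
By independence, the $w_p$ for $p\in\Gamma_i$ are the weights of $\psi_i$. Hence $F=\sum\psi_i$. By Proposition \ref{prop:residues}(3), $\Gamma$ comes from a unique point of $Z^\circ(R)$.
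\end{proof}

The last ingredient ensures that $Z^\circ$ is large.

\begin{proposition}\label{prop:roots}
Let $\Sigma$ be either a finite set of closed points of $Z$ or, if $k\subset\RR$, a compact subset of $Z(\RR)$. There are $f_i,g_i$ satisfying (a) and (b) such that $\Sigma\subset Z^\circ$. In the second case, we may also arrange that all the roots of the $B_i$ are real at every point of $\Sigma$.
\end{proposition}

\begin{proof}
The polynomials $P_i$ at a point of $Z$ do not depend on the choice of $f_i$ and $g_i$. If $\Sigma$ is finite, embed into $\CC$ the field generated by the coefficients of the $\epsilon_i$ and of the $P_i$ at the geometric points of $\Sigma$. In both cases the $P_i$ then range over a bounded set of complex polynomials. The estimates below are coefficientwise and uniform on this set.

For $i\ge1$, put
\[
G_1(t)=\prod_{j=1}^{n-1}(t+j),\qquad H_i(t)=\prod_{j=1}^{m_i-n+1}\Bigl(1+\frac tj\Bigr),
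\]
and let $E_i=\sqrt{\epsilon_i}/H_i\in1+tk[[t]]$. For a positive integer $\tau$, let $Q_i$ be the sum of $(\tau t)^{n-1}$ and the terms of degree less than $n-1$ in $G_1(\tau t)E_i(t)$. Then $g_i=Q_iH_i$ has degree $m_i$ and satisfies (a) with $G(t)=G_1(\tau t)$. As $\tau\to\infty$,
\[
B_i(t/\tau)=G_1(t)+O(1/\tau),\qquad\tau^{1-n}B_i(t)=t^{n-1}H_i(t)+O(1/\tau).
\]
Apply Rouch\'e's theorem on the circles of radius $1/3$ around the roots of $G_1$ and of $H_i$. For large $\tau$, the polynomial $B_i$ has exactly one root in each of the discs
\[
|\tau t+j|<\tfrac13\quad(1\le j\le n-1),\qquad|t+j|<\tfrac13\quad(1\le j\le m_i-n+1).
\]
These $m_i$ discs are disjoint when $\tau>2n$, so $B_i$ is squarefree. Fix such a $\tau$. This fixes the $\lambda_i$.

Let $f_0$ and $\hat g_0$ be the polynomials of degree less than $n$ that take the values prescribed in (b). Since $I$ is nonempty, $f_0\ne0$. Let $H_0$ be monic of degree $m_0-n$, with distinct roots chosen among the integers $-1,\dots,-m_0$ that are not roots of $f_0$. For a positive integer $\tau'$, put
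\[
g_0=\hat g_0+\tau'AH_0.
\]
Each root of $f_0$ is a root of $g_0$ for at most one $\tau'$, so (b) holds for all but at most $n-1$ values of $\tau'$. We have $B_0/\tau'=AH_0+O(1/\tau')$, and $AH_0$ has $m_0$ distinct integer roots. For large $\tau'$, Rouch\'e's theorem gives exactly one root of $B_0$ within distance $1/3$ of each.

All the discs are centered on the real axis. Hence the roots are real whenever the $B_i$ have real coefficients.
\end{proof}

The main theorem follows by combining these steps.

\begin{theorem}\label{thm:main}
Let $Y$ be a nonempty quasi-projective scheme over $k$.
\begin{enumerate}
\item Let $\Sigma\subset Y$ be a finite set of closed points. For every sufficiently large even $d$, there is a ternary form $F$ of degree $d$ over $k$ such that $W(F)$ is isomorphic to a dense open subscheme of $Y$ containing $\Sigma$.
\item Suppose $k=\RR$, $Y$ is affine and $Y(\RR)$ is nonempty and compact. For every sufficiently large even $d$, there is a real ternary form of degree $d$ whose real and complex ranks agree and whose space of minimal real decompositions is homeomorphic to $Y(\RR)$.
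\end{enumerate}
\end{theorem}

\begin{proof}
In case (1), enlarge $\Sigma$ so that it meets every irreducible component of $Y$, and replace $Y$ by an affine open neighborhood of $\Sigma$. In case (2), let $\Sigma=Y(\RR)$. By Propositions \ref{prop:reciprocal} and \ref{prop:shape}, an open neighborhood of $\Sigma$ is isomorphic to a scheme $Z$ defined by (\ref{eq:system}). For any even $d\ge3n^2$, choose $f_i,g_i$ as in Proposition \ref{prop:roots}. Then $Z^\circ$ contains $\Sigma$, so it is nonempty. Proposition \ref{prop:decompositions} gives $\rk(F)=r$ and $W(F)\cong Z^\circ$. This proves (1).

In case (2), $W(F)(\RR)\cong Z^\circ(\RR)=Y(\RR)$. Every real decomposition of length $r$ is a real point of $W(F)$. Conversely, at every real point the roots of the $B_i$ and the weights of the $\psi_i$ are real. This proves (2).
\end{proof}

\begin{proposition}\label{prop:effective}
There is a polynomial-time algorithm that does the following. Its input is a reciprocal system $Z$ over $\QQ$ and an integer that bounds all $|z_j|^{\pm1}$ on $Z(\RR)$. Its output is a ternary form $F$ over $\QQ$ and an integer $r\le\rk(F)$ such that $W_r(F)$ is isomorphic to an open subscheme of $Z$ containing $Z(\RR)$, and every real point of $W_r(F)$ is a real decomposition.
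\end{proposition}

\begin{proof}
We carry out the construction with $d=3n^2$ and $\Sigma=Z(\RR)$, which may be empty. Proposition \ref{prop:shape} requires only linear algebra, and $n$ is linear in the number of variables and equations.

We check that the recursion in Proposition \ref{prop:linear} produces numbers of polynomial length. Given an integer $M\ge n^2$, say that $\xi\in\QQ$ has \emph{order} at most $b$ if $M^b\xi\in\ZZ$ and $|\xi|\le M^b$. Orders add under multiplication, and a sum of at most $M$ numbers of order at most $b$ has order at most $b+1$. Choose $M$ of polynomial length so that the following have order at most $1$: the $\beta_{sj}$, the values at all $a_i$ of the Lagrange basis polynomials for each set $\{a_1,\dots,a_{2s-1}\}$, and the numbers $1/\rho_{j,j}(a_{2s})$ for $j\le s$. The values $\rho_{s,s}(a_i)$ are among these.

We claim that for $l\ge1$, every $\rho_{s,s-l}(a_i)$ has order at most $(5s-2)l$, and $\theta_{2s,l}$ has order at most $5sl$. We use induction on $s$, and then on $l$. By (\ref{eq:rho}) and Lagrange interpolation, $\rho_{s,s-l}(a_i)$ is a sum of at most $n^2$ terms of order at most $5(s-1)l+2$. This gives the first bound. By (\ref{eq:theta}), $\theta_{2s,l}$ is the quotient by $\rho_{s-l,s-l}(a_{2s})$ of a sum of at most $n$ terms of order at most $5sl-2$. This gives the second. So all orders are at most $5q^2$.

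The polynomials $P_i$ are linear in the $z_j^{\pm1}$, with coefficients of polynomial length. We can therefore compute a bound of polynomial length for their coefficients on $Z(\RR)$. In the proof of Proposition \ref{prop:roots}, the error terms on the circles are then at most $M'/\tau$, for a computable $M'$ of polynomial length, while the main terms have absolute value at least $3^{-d}/d!$. So $\tau$ can be chosen of polynomial length. The same then holds for $\tau'$, after testing $n$ consecutive values for coprimality. Finally, the values of $F$ on monomials are sums of residues of rational differentials over $\QQ$, which are computed in polynomial time by partial fractions.
\end{proof}

\begin{remark}
The ordered minimal decompositions of a form make up a closed subset of an affine space, so $W(F)$ contains no complete curve. Thus some shrinking of $Y$ is unavoidable in Theorem \ref{thm:main}(1). We do not determine the boundary of $W(F)$ in $\VSP(F,r)$, and we do not know which projective varieties occur up to isomorphism.
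\end{remark}

\begin{remark}
The construction can be read in terms of vector bundles, as in the correspondence between secant spaces and line subbundles used by Lange and Narasimhan \cite{LangeNarasimhan}. By Serre duality, $F$ is the class of an extension
\[
0\to\omega_C\to\mathcal E\to\OO_C(d)\to0,
\]
and a decomposition $\Gamma$ in the smooth locus of $C$ gives a lift of $\OO_C(d)(-\Gamma)$ to $\mathcal E$. The pair $(f_i,g_i)$ describes a splitting of $\mathcal E$ on $L_i$. At the points $p_i$ with $i\in I$, the gluing exchanges the two summands, and this produces the nonlinear equations.
\end{remark}

\section{Examples of varieties of sums of powers}\label{sec:examples}
We close by specializing the results of \S\ref{sec:construction}. All forms below are ternary.

\begin{example}[Finitely many decompositions]\label{ex:finite}
Let $Y$ be a nonempty finite scheme and take $\Sigma=Y$. Theorem \ref{thm:main} gives a form with $W(F)\cong Y$. In particular, for every $j\ge1$ there is a form with exactly $j$ minimal decompositions. If $Y$ is the spectrum of a local Artinian $\CC$-algebra with residue field $\CC$, then $F$ has a unique minimal decomposition, and that algebra is its deformation ring.
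\end{example}

\begin{example}[Birational types and singularities]\label{ex:birational}
If $Y$ is a complex variety, applying Theorem \ref{thm:main} to an affine open subset gives a form such that $\VSP(F,\rk F)$ is birational to $Y$. For instance, it can be birational to any abelian variety or to any variety of general type. If $(Y,y)$ is a pointed affine scheme of finite type, taking $\Sigma=\{y\}$ shows that $\OO_{Y,y}$ is a local ring of some $W(F)$.
\end{example}

\begin{example}[Fields of definition]
A binary form over $\QQ$ always has a minimal decomposition that is stable under the Galois group, since its scheme of minimal decompositions is open in a projective space. Now let $Y$ be defined over $\QQ$ by
\[
(t^2-13)(t^2-17)(t^2-221)=0.
\]
This scheme has a point over every completion of $\QQ$, but no rational point. The resulting ternary form has six minimal decompositions. Over every completion of $\QQ$ at least one of them is Galois stable, but none is Galois stable over $\QQ$.
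\end{example}

\begin{example}[Real decompositions]
By the Nash--Tognoli theorem \cite{Tognoli}, every closed smooth manifold is diffeomorphic to a real affine algebraic set. By Theorem \ref{thm:main}(2), every nonempty closed manifold is homeomorphic to the space of minimal real decompositions of a real form.
\end{example}

\begin{example}[The complex rank is NP-hard]\label{ex:partition}
Given integers $\nu_1,\dots,\nu_m$, it is NP-complete to decide whether $\sum\pm\nu_j=0$ for some choice of signs \cite{Karp}. The solutions are the points of the reciprocal system
\[
z_j=z_j^{-1}\quad(1\le j\le m),\qquad\sum_{j=1}^m\nu_jz_j=0.
\]
All its complex points are real and satisfy $|z_j|=1$. Proposition \ref{prop:effective} produces, in polynomial time, a form $F$ of degree $3(8m+6)^2$ and an integer $r$ such that $\rk(F)=r$ if a solution exists and $\rk(F)>r$ otherwise. In the first case the minimal decompositions correspond bijectively to the solutions. This proves the first statement of Corollary \ref{cor:hard}.
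\end{example}

\begin{example}[The real rank is $\exists\RR$-complete]\label{ex:etr}
It is $\exists\RR$-complete to decide whether a system of integer polynomials of degree at most two has a common zero in the unit ball \cite[Lemma 3.9]{Schaefer}. Add a variable $y_0$ and the equation $y_0^2+\sum_{i\ge1}y_i^2=1$, and add one variable for each sum $y_i+y_j$. We obtain a scheme $Y$ whose equations are affine-linear in the coordinates and their squares, and all coordinates lie in $[-2,2]$ on $Y(\RR)$. The proof of Proposition \ref{prop:reciprocal}, with $c=3$, gives a reciprocal system with the same real points, on which all coordinates lie in $[1,30]$.

Let $F$ and $r$ be given by Proposition \ref{prop:effective}. If $Y(\RR)$ is nonempty, then $F$ has a real decomposition of length $r$. Conversely, a real decomposition of length at most $r$ has length exactly $r$, so it gives a real point of $W_r(F)$ and hence of $Y$. Thus the real rank problem is $\exists\RR$-hard. It lies in $\exists\RR$, because the real rank is at most $\binom{d+2}2$ and a decomposition is a solution of explicit polynomial equations. This proves the second statement of Corollary \ref{cor:hard}.
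\end{example}

\begin{thebibliography}{99}

\bibitem{AAM} M. Abrahamsen, A. Adamaszek and T. Miltzow, The art gallery problem is $\exists\RR$-complete, \emph{J. ACM} 69 (2022), Art. 4.

\bibitem{AngeliniChiantini} E. Angelini and L. Chiantini, On the identifiability of ternary forms, \emph{Linear Algebra Appl.} 599 (2020), 36--65.

\bibitem{BCMT} J. Brachat, P. Comon, B. Mourrain and E. Tsigaridas, Symmetric tensor decomposition, \emph{Linear Algebra Appl.} 433 (2010), 1851--1872.

\bibitem{ComasSeiguer} G. Comas and M. Seiguer, On the rank of a binary form, \emph{Found. Comput. Math.} 11 (2011), 65--78.

\bibitem{DeParis} A. De Paris, The asymptotic leading term for maximum rank of ternary forms of a given degree, \emph{Linear Algebra Appl.} 500 (2016), 15--29.

\bibitem{EGH} D. Eisenbud, M. Green and J. Harris, Cayley--Bacharach theorems and conjectures, \emph{Bull. Amer. Math. Soc.} 33 (1996), 295--324.

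\bibitem{Hastad} J. H\aa stad, Tensor rank is NP-complete, \emph{J. Algorithms} 11 (1990), 644--654.

\bibitem{HillarLim} C. Hillar and L.-H. Lim, Most tensor problems are NP-hard, \emph{J. ACM} 60 (2013), Art. 45.

\bibitem{IarrobinoKanev} A. Iarrobino and V. Kanev, \emph{Power sums, Gorenstein algebras, and determinantal loci}, Lecture Notes in Math. 1721, Springer, 1999.

\bibitem{Karp} R. Karp, Reducibility among combinatorial problems, in \emph{Complexity of computer computations}, Plenum, 1972, 85--103.

\bibitem{LangeNarasimhan} H. Lange and M. S. Narasimhan, Maximal subbundles of rank two vector bundles on curves, \emph{Math. Ann.} 266 (1983), 55--72.

\bibitem{MMSV} M. Micha\l ek, H. Moon, B. Sturmfels and E. Ventura, Real rank geometry of ternary forms, \emph{Ann. Mat. Pura Appl.} 196 (2017), 1025--1054.

\bibitem{Mnev} N. Mn\"ev, The universality theorems on the classification problem of configuration varieties and convex polytopes varieties, in \emph{Topology and geometry: Rohlin Seminar}, Lecture Notes in Math. 1346, Springer, 1988, 527--543.

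\bibitem{Mukai} S. Mukai, Polarized K3 surfaces of genus 18 and 20, in \emph{Complex projective geometry}, London Math. Soc. Lecture Note Ser. 179, Cambridge Univ. Press, 1992, 264--276.

\bibitem{RanestadSchreyer} K. Ranestad and F.-O. Schreyer, Varieties of sums of powers, \emph{J. Reine Angew. Math.} 525 (2000), 147--181.

\bibitem{Schaefer} M. Schaefer, Realizability of graphs and linkages, in \emph{Thirty essays on geometric graph theory}, Springer, 2013, 461--482.

\bibitem{SchaeferStefankovic} M. Schaefer and D. \v{S}tefankovi\v{c}, The complexity of tensor rank, \emph{Theory Comput. Syst.} 62 (2018), 1161--1174.

\bibitem{Shitov} Y. Shitov, How hard is the tensor rank?, arXiv:1611.01559.

\bibitem{Sylvester} J. J. Sylvester, On a remarkable discovery in the theory of canonical forms and of hyperdeterminants, \emph{Philos. Mag.} 2 (1851), 391--410.

\bibitem{Tognoli} A. Tognoli, Su una congettura di Nash, \emph{Ann. Scuola Norm. Sup. Pisa} 27 (1973), 167--185.

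\bibitem{Vakil} R. Vakil, Murphy's law in algebraic geometry: badly-behaved deformation spaces, \emph{Invent. Math.} 164 (2006), 569--590.

\end{thebibliography}

\end{document}
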